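# Uniformly large monodromy of abelian varieties with real multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** The monodromy group of a family of abelian varieties over a complex curve governs the Galois action on its torsion points. We consider families with real multiplication and without isotrivial factor. We show that the closure of the monodromy group contains a congruence subgroup whose level depends only on the dimension of the fibres and the gonality of the base. For these families we obtain the function field forms of Serre's uniformity problem, of Coleman's conjecture and of the Frey–Mazur conjecture.

## 1 Introduction

Since Serre's open image theorem [Se], the study of torsion points on abelian varieties has been guided by several uniformity problems. Fix the dimension of the abelian variety and the degree of its field of definition. *Serre's uniformity problem* asks for a uniform bound on the index of the Galois image. *Coleman's conjecture* predicts that only finitely many endomorphism rings occur (cf. [BFGR]). The *Frey–Mazur conjecture* predicts that for large $N$ the $N$-torsion determines the isogeny class. All three have geometric versions, in which $\mathbb Q$ is replaced by $\mathbb C(t)$ and isotrivial factors are excluded. The Galois image is then the closure of a monodromy group, and the degree of the field becomes the gonality of a curve.

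For elliptic curves the geometric problems are well understood. Uniform open image theorems follow from the growth of the genus and the gonality of modular curves (cf. [Ab, CH]). Bakker and Tsimerman proved the Frey–Mazur conjecture for prime $N$ in [BT1]. In higher dimension, [CT] and [EHK] treat the congruence covers of one fixed family, with bounds depending on that family. Bounds independent of the family are known for full level structures [HT] and for rational torsion points, see [BT2] for real multiplication and the preprint [LY] for the general case. Rousseau and Touzet [RT] proved the Green–Griffiths–Lang conjecture for Hilbert modular varieties up to finitely many exceptions. To our knowledge, the three problems have remained open already for abelian surfaces over $\mathbb C(t)$ with real quadratic endomorphism algebra.

In this article we solve them for all abelian varieties with real multiplication. One step of our proof parallels an idea of Schlage-Puchta and Weitze-Schmithüsen [SW]. They control all congruence quotients of a Veech group by a few elements that are visible in the geometry: they isolate one prime at a time, and generate the local factor by two transversal parabolics. We first give a criterion of this kind over number fields. In it, $\|x\|$ is the largest modulus of a conjugate of $x$, a superscript $1$ denotes elements of reduced norm one, and $\Gamma^{(2)}$ is the group generated by the squares in $\Gamma$.

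**Theorem 1.** *For all $n,H$ there is an integer $m\geq1$ with the following property. Let $E=E_1\times\dots\times E_r$ be a product of number fields of total degree at most $n$. Let $D=D_1\times\dots\times D_r$ be a quaternion algebra over $E$, let $\mathcal O\subset D$ be a $\mathbb Z$-order and let $\Gamma\subset\mathcal O^1$ be a subgroup. Suppose:*

- *A) For each $i$ the projection of $\Gamma$ to $D_i$ contains elements $a_i,b_i$ with $\|\operatorname{tr}a_i\|,\|\operatorname{tr}b_i\|,\|\operatorname{tr}a_ib_i\|\le H$ and $\operatorname{tr}[a_i^s,b_i^s]\ne2$ for all $s\ge1$.*
- *B) The traces of $\Gamma^{(2)}$ generate an order $R$ of $E$ with $|\operatorname{disc}R|\le H$.*

*Then the closure of $\Gamma$ in $\widehat{\mathcal O}^1$ contains all elements congruent to $1$ modulo $m$. Moreover, only finitely many rings $\mathcal O$ occur.*

An abelian variety $A$ over $K$ has *real multiplication* if $\operatorname{End}(A_{\bar K})\otimes\mathbb Q$ has a unital subalgebra $F$ which is a product of totally real fields, with $\dim_{\mathbb Q}F=\dim A$. This class is closed under products. Let $G(A)$ be the group of automorphisms of the adelic Tate module which commute with $\operatorname{End}(A_{\bar K})$ and preserve the Weil pairing of a polarisation.

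**Theorem 2.** *For all $g,d$ there are an integer $m\geq 1$ and a finite set $\mathcal E$ of rings with the following property. Let $[K:\mathbb C(t)]\le d$. Let $A$ and $A'$ be abelian varieties over $K$ of dimension at most $g$, with real multiplication and without isotrivial factor over $\bar K$. Then:*

- *i) The image of $\operatorname{Gal}(\bar K/K)$ contains every element of $G(A)$ which acts trivially on $A[m]$.*
- *ii) $\operatorname{End}(A_{\bar K})$ is isomorphic to a ring in $\mathcal E$.*
- *iii) If $A[N]\cong A'[N]$ as Galois modules for some integer $N>m$, then $A_{\bar K}$ and $A'_{\bar K}$ are isogenous.*

The algebra $F$ is not fixed in advance. As a consequence, on all but finitely many Hilbert modular surfaces every rational or elliptic curve is a Hirzebruch–Zagier curve (Corollary 12). Our constants are not explicit, and we make no claim for abelian varieties without real multiplication.

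Condition A) is verified in Section 4 by means of the planar separator theorem, which Lackenby [La] used earlier for a finiteness theorem on congruence link complements. Condition B) is verified in Section 5. There we use an idea of Hwang–To and Bakker–Tsimerman [HT, BT1]: a curve has little area near subvarieties which repel each other.

## 2 Preliminaries

In this section we fix notation and bring the base curve into a convenient form. For background we refer to [MR] for quaternion algebras, to [De] for Hodge theory and to [FC] for moduli of abelian varieties.

**Traces.** There are only finitely many algebraic integers $x$ of bounded degree and bounded $\|x\|$. Two matrices $a,b\in\mathrm{SL}_2$ over a field have a common eigenvector over the algebraic closure if and only if $\operatorname{tr}[a,b]=2$. Otherwise $1,a,b,ab$ is a basis of the matrix algebra. Its multiplication table and $\operatorname{tr}[a,b]$ are given by integral polynomials in $\operatorname{tr}a$, $\operatorname{tr}b$, $\operatorname{tr}ab$.

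**Monodromy and period maps.** Let $A\neq0$ be as in Theorem 2. After enlarging $K$, and replacing $d$ by $3^{4g^2}d$, we assume from now on that the points of $A[3]$ are rational over $K$. Then $A$ is semistable and all its endomorphisms are defined over $K$ [Si].

Let $B$ be the compact curve with function field $K$. Let $S\subset B$ be a hyperbolic Zariski open subset over which $A$ has good reduction. Let $V$ be the first integral homology of a fibre and $\Gamma\subset\mathrm{GL}(V)$ the monodromy group. Its closure is the Galois image. Since $\Gamma$ is trivial modulo $3$, no root of unity other than $1$ is an eigenvalue of an element of $\Gamma$. Hence

$$\gamma\text{ and }\gamma^s\text{ have the same eigenvectors for all }\gamma\in\Gamma,\ s\ge1.\tag{1}$$

The algebra $F$ splits $V_{\mathbb R}$ into $\dim A$ non-zero real variations of Hodge structure $V_\sigma$ of weight one, indexed by the homomorphisms $\sigma:F\to\mathbb R$. Each therefore has rank two. It yields a representation $\rho_\sigma:\Gamma\to\mathrm{SL}_2(\mathbb R)$ and an equivariant holomorphic map $z_\sigma:\tilde S\to\mathbb H$.

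**Analysis on the base.** Give $S$ its complete hyperbolic metric, with area measure $\mu$. Let $w_\sigma$ be the squared norm of the derivative of $z_\sigma$ for the hyperbolic metrics. By the Schwarz lemma $w_\sigma\le1$, and

$$\Delta\log\operatorname{Im}z_\sigma=-w_\sigma,\qquad|\nabla\log\operatorname{Im}z_\sigma|^2=w_\sigma.$$

We will use three facts.

- (F1) Cutting off in the cusps gives compactly supported Lipschitz functions $\chi_\nu\uparrow1$ with $\int|\nabla\chi_\nu|\to0$. In particular $\int_S\Delta f=0$ if $\nabla f$ and $\Delta f$ are bounded.
- (F2) If $\Phi\le0$ is locally integrable and $\Delta\Phi\ge f\mu$ as distributions, with $f$ integrable, then $\int_Sf\le0$. Indeed, near a puncture add to $\Phi$ a subharmonic potential of $|f|\mu$. The sum is subharmonic and bounded above, so it extends across the puncture. Thus the inequality holds on $B$, where $\Delta\Phi$ has total mass zero.
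- (F3) Let $U\subset S$ be a connected polygonal region such that $\rho_\sigma$ is reducible over $\mathbb C$ on $\pi_1(U)$. Then for every compactly supported Lipschitz function $\chi\ge0$ we have $\int_U\chi w_\sigma\le\int_U|\nabla\chi|+\int_{\partial U}\chi$. Indeed, the monodromy of $U$ fixes a point of $\partial\mathbb H$ or of $\mathbb H$. It then preserves a primitive of the area form of norm at most $1$, namely $dx/y$ or $(\cosh r-1)\,d\vartheta$ in suitable coordinates. Now apply Stokes' theorem.

**Lemma 1.** *The algebra $D=\mathbb Q[\Gamma]$ is a quaternion algebra over a subalgebra $E\subset F$, and $D\otimes\mathbb R=M_2(\mathbb R)^n$ with $n=\dim_{\mathbb Q}E$. The $n$ factors correspond to the isomorphism classes of the $\rho_\sigma$, and these remain distinct on every finite index subgroup. Moreover $\operatorname{End}(A)=\operatorname{End}_\Gamma(V)$.*

*Proof.* As $A$ has no isotrivial factor, every field factor of $F$ has an embedding $\sigma$ with $z_\sigma$ non-constant. By (F1) and (F3) with $U=S$, this $\rho_\sigma$ is absolutely irreducible. So are its Galois conjugates, hence all the $\rho_\sigma$. This gives the structure of $D\otimes\mathbb R$. The centre $E$ acts by a scalar on each $V_\sigma$, so $E\subset F$.

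By the theorem of the fixed part [De, 4.1.2], $\operatorname{Hom}_\Gamma(V_\sigma,V_\tau)$ is a real Hodge structure of weight zero. It has dimension at most one, so it is of type $(0,0)$. Hence $\operatorname{End}_\Gamma(V)=\operatorname{End}(A)$ by [De, 4.4.3]. The same argument applies over any finite extension of $K$, where $\operatorname{End}(A)$ is unchanged. So no new isomorphisms appear there. ∎

We index the factors by $j=1,\dots,n$ and write $\rho_j$, $w_j$ and $z=(z_j):\tilde S\to\mathbb H^n$. Every idempotent of $E$ cuts out an abelian subvariety of $A$ which again satisfies our assumptions. Its monodromy group is the corresponding projection of $\Gamma$.

**Lemma 2.** *The variety $A$ descends, with its $3$-torsion points, to a field $K'$ with $\mathbb C(t)\subset K'\subset K$, over which $S$ can be chosen as follows. It is an unramified cover of degree at most $d$ of a punctured sphere, and*

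$$\mu(S)\le C_0\sum_j\int_Sw_j,\qquad C_0=C_0(g,d).\tag{2}$$

*Proof.* By Zarhin's trick [Za], $Z=(A\times A^\vee)^4$ has a principal polarisation over $K$. With a level $3$ structure it defines a point of the fine moduli space $\mathcal A_{8\dim A,3}$. Let $K'$ be generated over $\mathbb C(t)$ by the coordinates of this point. Then $Z$ and its $3$-torsion points descend to $K'$. By [Si] so does the projector onto $A$.

Let $B'$ be the curve of $K'$. Embed the Satake compactification in a projective space by modular forms of a fixed weight, and let $e\ge1$ be the degree of the resulting map from $B'$. It is a fixed multiple of the degree of the Hodge bundle of $Z$. That degree is the curvature integral $\frac8{4\pi}\sum_\sigma\int w_\sigma$ (cf. [FC, Ch. V]). So $e=O(\sum_j\int w_j)$.

A general ratio $x$ of linear forms satisfies $K'=\mathbb C(t,x)$ and has degree at most $e$. Hence $B'$ has genus at most $de$, and $t$ has $O(e)$ branch values. The boundary of the Satake compactification is defined by equations of bounded degree, so there are $O(e)$ points of bad reduction. Remove from $\mathbb P^1$ their images, the branch values and $0,1,\infty$. Let $S$ be the preimage of what remains. Then $\mu(S)=O(e)$ by Gauss–Bonnet. ∎

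In Sections 4 and 5, $S$ denotes this surface and $\Gamma'$ its monodromy group. The group $\Gamma'$ contains $\Gamma$ with index at most $d$, satisfies (1), and spans the same algebra $D$. Put $q=2\cdot d!$. Then $\gamma^q\in\Gamma^{(2)}$ for all $\gamma\in\Gamma'$.

## 3 A criterion for having bounded level

We use the notation of Theorem 1. Put $O_p=O_E\otimes\mathbb Z_p$, $\mathcal O_p=\mathcal O\otimes\mathbb Z_p$ and

$$T(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad T'(s)=\begin{pmatrix}1&0\\s&1\end{pmatrix}.$$

In [SW] a prime is isolated by raising parabolics to powers given by Bézout's identity. Our group need not contain any parabolic. We therefore find them in its closure, where a Sylow subgroup and a commutator do the same job.

**Lemma 3.** *Let $p\ge7$ and $\mathcal O_p=M_2(O_p)$. If a closed subgroup $G\subset\widehat{\mathcal O}^1$ projects onto $\mathrm{SL}_2(O_p)$, then it contains $\mathrm{SL}_2(O_p)\times\{1\}$.*

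*Proof.* Let $P$ be a Sylow pro-$p$ subgroup of the preimage of $T(O_p)$ in $G$. It maps onto $T(O_p)$. Apply the Frattini argument in the preimage of the upper triangular group. It gives an element $h\in G$ which normalises $P$ and whose $p$-component is upper triangular with diagonal $(2,\frac12)$.

Let $\ell\neq p$. The image of $P$ in $\mathcal O_\ell^1$ is finite, because $\mathcal O^1_\ell$ has an open pro-$\ell$ subgroup. In each factor $\mathrm{SL}_2(\bar{\mathbb Q}_\ell)$ this image has odd order and so is cyclic. Comparing eigenvalues, $h$ conjugates a generator to itself or to its inverse. So $h^2$ centralises the image.

Thus, if $x\in P$ has $p$-component $T(s)$, then $h^2xh^{-2}x^{-1}$ has $p$-component $T(15s)$ and is trivial at all other primes. Hence $G\supset T(O_p)\times\{1\}$. In the same way $G\supset T'(O_p)\times\{1\}$. These two groups generate $\mathrm{SL}_2(O_p)$, since $O_p$ is a product of local rings. ∎

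The surjectivity needed here follows by Ribet's method.

**Lemma 4.** *Let $p\ge7$ be unramified in $E$, with $\mathcal O_p=M_2(O_p)$ and $R\otimes\mathbb Z_p=O_p$. Suppose that every $\operatorname{tr}[a_i^{60},b_i^{60}]-2$ is prime to $p$. Then $\Gamma$ is dense in $\mathrm{SL}_2(O_p)$.*

*Proof.* Let $\mathbb F$ be a residue field of $O_p$. By Dickson's theorem, the image of $\Gamma$ in $\mathrm{SL}_2(\mathbb F)$ is reducible over $\bar{\mathbb F}$, or its projective image is dihedral, $A_4$, $S_4$, $A_5$, or conjugate to $\mathrm{PSL}_2(\mathbb F')$ or $\mathrm{PGL}_2(\mathbb F')$ for a subfield $\mathbb F'$. In all but the last two cases any two $60$th powers have a common eigenvector, which is excluded. So the traces of $\Gamma^{(2)}$ lie in $\mathbb F'$. Thus $\mathbb F'=\mathbb F$, and the image is $\mathrm{SL}_2(\mathbb F)$.

Suppose the image in the product of two such factors is proper. By Goursat's lemma the two representations then agree up to conjugation, a field isomorphism and a sign character. On $\Gamma^{(2)}$ their traces correspond under the field isomorphism. This contradicts $R\otimes\mathbb Z_p=O_p$.

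We conclude with two facts from [Ri, §§2–3]. A subgroup of a product of perfect finite groups which surjects onto each factor and each pair of factors is the whole product. For unramified $p\ge5$, a closed subgroup of $\mathrm{SL}_2(O_p)$ which surjects onto $\mathrm{SL}_2(O_p/p)$ is the whole group. ∎

*Proof of Theorem 1.* There are finitely many pairs $(E,R)$ and finitely many trace triples in A). The triples determine $D$ together with the $a_i,b_i$, so we may fix all these data. Let $c=[O_E:R]$. As $\operatorname{tr}\gamma=\gamma+\gamma^{-1}$, we have

$$cO_E\subset R\subset\mathbb Z[\Gamma].\tag{3}$$

So $\mathcal O$ contains the lattice $c\prod_iO_{E_i}[a_i,b_i]$, and is contained in its dual for the trace form. This leaves finitely many $\mathcal O$, and we fix one. By Lemmas 3 and 4 there is a $p_0$, independent of $\Gamma$, such that the closure of $\Gamma$ contains $\prod_{p\ge p_0}\mathcal O_p^1$.

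It remains to treat $J=\prod_{p<p_0}\mathcal O_p^1$. If the theorem fails, there are groups $\Gamma_\nu$ with closures $G_\nu\subset J$ such that no open subgroup lies in infinitely many $G_\nu$. Pass to a subsequence along which the images in each finite continuous quotient of $J$ stabilise. The stable images define a closed subgroup $G_\infty$. Its projection to $D_i\otimes\mathbb Q_p$ contains $a_i$ and $b_i$. By A) no finite index subgroup of $\langle a_i,b_i\rangle$ is reducible, so this group is Zariski dense in $\mathrm{SL}_2$.

Fix $p<p_0$. Let $\mathfrak g\subset\prod_j\mathfrak{sl}_2(\bar{\mathbb Q}_p)$ be the scalar extension of the Lie algebra of the image of $G_\infty$ in $\mathcal O_p^1$. Each projection of $\mathfrak g$ is non-zero and is normalised by a Zariski dense group, so it equals $\mathfrak{sl}_2$. If $\mathfrak g$ is proper, then its projection to some pair of factors is the graph of an automorphism. The two representations of $G_\infty$ are then conjugate up to sign. So two distinct homomorphisms $E\to\bar{\mathbb Q}_p$ agree on the traces of $G_\infty^{(2)}$. By the choice of the subsequence they agree on $R$ modulo every power of $p$, which is absurd. Hence $G_\infty$ has open image in each $\mathcal O_p^1$.

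A closed subgroup of a product of pro-$p$ groups for distinct $p$ is the product of its projections. Thus $G_\infty$ contains an open normal subgroup $J_1$ of $J$ which is a product of finitely generated pro-$p$ groups. The Frattini subgroup $J_2$ of $J_1$ is open. For large $\nu$ we have $(G_\nu\cap J_1)J_2=J_1$, and so $G_\nu\supset J_1$. This is a contradiction. ∎

## 4 Short loops with irreducible monodromy

In this section we cut $S$ into pieces of bounded size and show that many of them have irreducible monodromy. We use the following result of Lipton and Tarjan [LT]. For every $\eta>0$ there is a $k_0$ such that from any finite planar graph one can delete a proportion at most $\eta$ of the vertices so that all remaining components have at most $k_0$ vertices.

**Lemma 5.** *For every $\varepsilon>0$ there is an $r_1=r_1(\varepsilon,d)$ with the following property. There are a compactly supported Lipschitz function $\chi:S\to[0,1]$ and compact connected polygonal regions $U$, with disjoint interiors and intrinsic diameter at most $r_1$, such that*

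$$\Big(\mu(S)-\sum_U\int_U\chi\Big)+\sum_U\Big(\int_U|\nabla\chi|+\int_{\partial U}\chi\Big)\le\varepsilon\mu(S).$$

*Proof.* We first work on the punctured sphere $S_0$ covered by $S$. By the collar lemma its $\delta'$-thin part has area $O(\delta')\mu(S_0)$. Let $\chi$ be equal to $1$ on the $\delta'$-thick part and decrease linearly to $0$ at distance $1$ from it. For small $\delta'$ we have $\int(1-\chi+|\nabla\chi|)\le\frac\varepsilon2\mu(S_0)$. The support of $\chi$ is $\delta$-thick for some $\delta=\delta(\varepsilon)<1$.

Take the Voronoi cells of a maximal $\delta/10$-separated subset of $S_0$, and keep those which meet the support of $\chi$. They are convex polygons of diameter and perimeter $O(\delta)$ and of area comparable to $\delta^2$. Joining cells which share an edge gives a planar graph. Apply the separator theorem to it. The deleted cells have total area and perimeter $O(\eta/\delta)\mu(S_0)$, which is at most $\frac\varepsilon2\mu(S_0)$ for small $\eta$.

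The remaining components give regions of at most $k_0$ cells. Where $\chi>0$, their boundaries lie in the boundaries of deleted cells. Finally, pull $\chi$ back to $S$ and take the components of the preimages of the regions. Each consists of at most $dk_0$ cells. ∎

**Proposition 6.** *There are $r_0,c_0>0$, depending only on $g$ and $d$, with the following property. Let $X$ be the set of points of $S$ at which there are loops $a,b$ of length at most $r_0$ with $\operatorname{tr}\rho_j([a,b])\ne2$ for some $j$. Then $\mu(X)\ge c_0\mu(S)$.*

*Proof.* Apply Lemma 5 with $\varepsilon=1/(2gC_0)$, and put $r_0=4r_1+2$. For $x\in U$, the group $\pi_1(U,x)$ is generated by loops of length at most $2r_1+1$.

Suppose that some $\rho_j$ is irreducible over $\mathbb C$ on this group. We claim that $x\in X$. Take a generator $a$ with non-scalar image. We are done unless every generator shares an eigenline with $a$. In that case $a$ has two eigenlines, some generator $b_1$ fixes only the first of them, and some generator $b_2$ fixes only the second. Then $b=b_1b_2$ fixes neither, which proves the claim.

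So (F3) applies, for all $j$, to each region not contained in $X$. With (2) and $w_j\le1$ we obtain

$$\mu(S)/C_0\le\sum_j\int_Sw_j\le n\mu(X)+n\varepsilon\mu(S).$$

Since $n\le g$, we may take $c_0=\varepsilon$. ∎

## 5 Small elements of the trace ring

The following proposition is the main step towards condition B).

**Proposition 7.** *For every totally real field $k$ there is an $M=M(g,d,k)$ with the following property. Suppose that $k$ is a proper unital subalgebra of $E$. Let $R_k$ be the ring generated by $O_k$ and the traces of $\Gamma^{(2)}$. Then $R_k$ contains an element $x\notin k$ with $\|x\|\le M$.*

Until the end of its proof we assume, to the contrary:

$$\text{every }x\in R_k\text{ with }\|x\|\le M\text{ lies in }k.\tag{H}$$

We will derive a contradiction for large $M$. The constants $C,C_1,C_2,\dots$ depend only on $g,d,k$, and $C$ may change from line to line.

Let $\mathcal R\subset D$ be the ring generated by $O_k$ and the $q$-th powers in $\Gamma'$. It is a finitely generated $\mathbb Z$-module, it is normalised by $\Gamma'$, and its traces lie in $R_k$. Give $\mathbb H^n$ the maximum of the hyperbolic distances in the factors. For $a\in M_2(\mathbb R)$ and $\zeta=\gamma i$ with $\gamma\in\mathrm{SL}_2(\mathbb R)$, let $\|a\|_\zeta$ be the operator norm of $\gamma^{-1}a\gamma$. For $a\in D$ and $z\in\mathbb H^n$ put $\|a\|_z=\max_j\|a_j\|_{z_j}$. Then $\log\|a\|_z$ is $1$-Lipschitz in $z$, and $\|\operatorname{tr}ab\|\le2\|a\|_z\|b\|_z$.

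**Forms of $D$ over $k$.** Let $X'$ be the $1$-neighbourhood of $X$, and let $x\in\tilde S$ lie above $X'$. The loops of Proposition 6 give deck transformations which move $x$ by at most $r_0+2$. Let $\alpha,\beta\in\mathcal R$ be the $q$-th powers of their monodromies. By the Schwarz lemma they have norm at most $C$ at $z(x)$.

For large $M$, assumption (H) puts the traces of $\alpha,\beta,\alpha\beta$ in $k$. By (1), $\operatorname{tr}[\alpha,\beta]-2$ is then a non-zero element of $k$. So $\Lambda=O_k[\alpha,\beta]$ is an order in a quaternion algebra $Q$ over $k$, and $Q\otimes_kE=D$. The triple $(\Lambda,\alpha,\beta)$ belongs to a finite list up to isomorphism, and $\Lambda$ has a $\mathbb Z$-basis of norm at most $C$ at $z(x)$. Let $\mathcal Q$ be the set of all subalgebras $Q$ obtained in this way. It is invariant under conjugation by $\Gamma'$.

Write $j\sim l$ if the $j$-th and $l$-th homomorphisms $E\to\mathbb R$ agree on $k$. Each class has at least two elements. For $Q\in\mathcal Q$ and $j\sim l$ there is a real matrix $e_{jl}$ of determinant $\pm1$, unique up to sign, such that $a_l=e_{jl}a_je_{jl}^{-1}$ for all $a\in Q$. It acts on $\mathbb H$ as a holomorphic or antiholomorphic isometry. Put

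$$u_{jl}(z)=\frac{\big|\det\big(\binom{z_l}{1},\,e_{jl}\binom{z_j}{1}\big)\big|^2}{\operatorname{Im}z_j\operatorname{Im}z_l},\qquad u_Q=\sum_{j\sim l,\ j<l}u_{jl}.$$

If $\delta$ is the distance from $e_{jl}z_j$ to $z_l$, then $u_{jl}$ equals $4\sinh^2(\delta/2)$ for $\det e_{jl}=1$, and $4\cosh^2(\delta/2)$ for $\det e_{jl}=-1$. Hence $z$ is within distance $\sqrt{u_Q(z)}$ of

$$\mathbb H_Q=\{z:\ z_l=e_{jl}z_j\text{ for all }j\sim l\}\cong\mathbb H^{[k:\mathbb Q]}.$$

We regard functions on $\mathbb H^n$ also as functions on $\tilde S$, and take all derivatives there. No $u_{jl}$ vanishes identically on $\tilde S$. Otherwise $\rho_l=\pm e_{jl}\rho_je_{jl}^{-1}$, contrary to Lemma 1. Thus $\Delta\log u_{jl}\ge w_j+w_l$ as distributions. With $w_{\min}=\min_jw_j$ we get

$$\Delta\log u_Q\ge w_{\min},\qquad|\nabla u_Q|\le C(1+u_Q).\tag{4}$$

For the first inequality, subtract a local potential of $w_{\min}$ and use that $\log\sum e^{f_i}$ is subharmonic when the $f_i$ are. The second follows from $|\nabla\delta|\le2$.

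**Lemma 8.** *If $Q$ is constructed at $x$, then $u_Q(x)\le C$. Moreover $\int_{X'}w_{\min}\ge\mu(S)/C$.*

*Proof.* The matrices $\alpha_j,\beta_j$ have bounded norm both at $z_j(x)$ and at $e_{jl}^{-1}z_l(x)$. Up to conjugation there are finitely many such pairs, and each generates $M_2(\mathbb R)$. The set of points at which a basis of $M_2(\mathbb R)$ has bounded norm is bounded. This proves the first claim.

Next we show that $\int_{B(x,1)}w_{\min}\ge1/C$ for $x\in\tilde S$ above $X$. Otherwise take a sequence of examples in which the integral tends to zero. Normalise $\tilde S$ to be the unit disc, with $x=0$ and $z_j(0)=i$. Along a subsequence the maps $z_j$, the two deck transformations and the matrices $\alpha_j,\beta_j$ converge, and $\operatorname{tr}[\alpha_j,\beta_j]\neq 2$ is constant. No limit map is constant, since otherwise the limit matrices would fix $i$ and commute. So in the limit $w_{\min}$ has only isolated zeros, which is a contradiction. Integrating over $X$ and interchanging the integrals gives

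$$\mu(X)/C\le\operatorname{area}(B(x,1))\int_{X'}w_{\min}.$$

Now use Proposition 6. ∎

Lemma 8 says that the curve has much area near the sets $\mathbb H_Q$. We will contradict this by means of (4). The difficulty is that different $\mathbb H_Q$ come close to each other in the cusps.

**Parabolics and heights.** The group $\Lambda^1$ acts on $\mathbb H_Q$ either cocompactly or as a group commensurable with a Hilbert modular group. Reduction theory (cf. [vdG, Ch. I]) for our finitely many orders gives a constant $C_1$ with the following property. For every $z'\in\mathbb H_Q$ there is a point $z^0\in\mathbb H_Q$ at which $\Lambda$ has a $\mathbb Z$-basis of norm at most $C_1$, and one of the following holds.

- We have $z'=z^0$. In this case put $s=0$.
- There are $s>0$ and a non-zero nilpotent $N\in\Lambda$ with $\|N\|_{z^0}\le C_1$, such that each $z'_j$ is obtained by moving $z_j^0$ a distance $s$ towards the fixed point of $1+N_j$.

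Put $C_2=2C_1^2$. Let $\mathcal N$ be the set of nilpotents $N\in\mathcal R$ for which there is a $b\in\mathcal R$ with $\operatorname{tr}Nb\in E^\times$ and $\|\operatorname{tr}Nb\|\le C_2$. This set is $\Gamma'$-invariant and may be empty. It contains the nilpotents above, since we may take $b$ in the basis of $\Lambda$. For those, all conjugates of the algebraic integer $\operatorname{tr}Nb$ are bounded below, so $\|N_j\|_{z_j^0}\ge1/C$ for all $j$.

For $N\in\mathcal N$ put $y_j^N(z)=1/\|N_j\|_{z_j}$. In coordinates with $1+N_j=T(\pm1)$ this is $\operatorname{Im}z_j$. So it is a positive harmonic function on $\tilde S$ with $|\nabla\log y_j^N|\le1$. Let $h_i^N$ be the geometric mean of the $y_j^N$ over the embeddings $j$ of the field $E_i$.

**Lemma 9.** *Let $N,N'\in\mathcal N$ and $1\le i\le r$. If their components in $D_i$ are not proportional, then $h_i^Nh_i^{N'}\le1$. If they are proportional, then $h_i^{N'}/h_i^N$ is a constant in $[1/C_2,C_2]$.*

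*Proof.* In the first case the $i$-th component of $\operatorname{tr}NN'$ is a non-zero algebraic integer. Its conjugates satisfy $|\operatorname{tr}N_jN_j'|\le1/(y_j^Ny_j^{N'})$. Take the norm. In the second case $N'=\lambda N$ in $D_i$ with $\lambda\in E_i^\times$. Then $\lambda\operatorname{tr}Nb=\operatorname{tr}N'b$ is a non-zero algebraic integer, which bounds the norm of $\lambda$ from below. The upper bound follows by symmetry. ∎

Put $h=\max(1,\sup_{N\in\mathcal N}h_1^N)$. By Lemma 9, on $\{h>1\}$ this function is locally a constant multiple of some $h_1^N$. So $\log h$ is $\Gamma'$-invariant and $1$-Lipschitz, and on $\{h>1\}$ it is smooth with $-1\le\Delta\log h\le0$.

At the points $z^0$ we have $h\le2C_1$. Indeed, every element of $\mathcal N$ has non-zero trace pairing in $E_1$ with some basis element of $\Lambda$, and we take the norm.

Now let $z\in\mathbb H^n$ be arbitrary. Apply reduction theory to a point $z'\in\mathbb H_Q$ within distance $\sqrt{u_Q(z)}$ of $z$. We obtain

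$$|\log h(z)-s|\le C+\sqrt{u_Q(z)},\qquad|\log y_j^N(z)-s|\le C+\sqrt{u_Q(z)},\tag{5}$$

where the second inequality applies if $s>0$.

**Lemma 10.** *Let $Y\ge1$, and suppose that $M$ is large in terms of $Y,g,d,k$. Then the sets $\{u_Qh^2\le Y\}$, $Q\in\mathcal Q$, form a locally finite family of pairwise disjoint sets.*

*Proof.* If such a set meets a given compact set, then $\Lambda$ has a basis in a fixed bounded subset of $\mathcal R$. This gives local finiteness.

Suppose that $z$ lies in the sets of $Q$ and $Q'$. We claim that there is a point at which both orders $\Lambda,\Lambda'$ have bases of norm bounded in terms of $Y,g,d,k$. By (5) there is an $h_0=h_0(Y,g,d,k)$ such that $h(z)>h_0$ implies $s,s'>0$ and $y_j^N(z),y_j^{N'}(z)>1$ for all $j$. If $h(z)\le h_0$, then $s$ and $s'$ are bounded, and $z$ itself will do.

Otherwise $N$ and $N'$ are proportional in every factor, by Lemma 9. Put their common fixed point at $\infty$ in each factor. Consider the map which divides all imaginary parts by the number $h(z)$. It is $h(z)$-Lipschitz, and $z$ is within $\sqrt Y/h(z)$ of $z'$. So the image of $z$ is within $\sqrt Y+|s-\log h(z)|$ of $z^0$, and this is bounded by (5). The same holds for $Q'$, which proves the claim.

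For basis elements $b\in\Lambda$ and $b'\in\Lambda'$, the trace $\operatorname{tr}bb'$ is therefore bounded. By (H) it lies in $k$. The trace form of $Q$ is non-degenerate and $D=Q\otimes_kE$, so $b'\in Q$. Thus $Q'=Q$. ∎

These sets become very narrow in the cusps, so cut-off functions on them have large gradients. The next lemma controls these. Fix a constant $C_3$. Call a point *$N$-balanced* if $\min_jy_j^N>3$ and $\max_jy_j^N<C_3\min_jy_j^N$. Put

$$P_N=\sum_{j<l}\frac{|\nabla(y_j^N-y_l^N)|^2}{1+(y_j^N-y_l^N)^2}.$$

Let $P(x)$ be the supremum of $P_N(x)$ over all $N\in\mathcal N$ for which $x$ is $N$-balanced, and $0$ if there is none. This function descends to $S$.

**Lemma 11.** *We have $\int_SP\le C\mu(S)$.*

*Proof.* Let $\varphi$ be the function with $\varphi(0)=\varphi'(0)=0$ and $\varphi''(v)=1/(1+v^2)$. Then $0\le\varphi(v)\le2|v|$. On $\mathbb R_{>0}^n$ consider the positive concave function

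$$f(y)=\min\Big(2n\sum_jy_j-\sum_{j<l}\varphi(y_j-y_l),\ \ 2n^2C_3\min_jy_j\Big).$$

Near an $N$-balanced point, $f(y^N)$ is given by the first entry. Hence $-\Delta f(y^N)=P_N$ there.

Let $\xi\subset\mathcal N$ be a class of elements which are proportional over $E^\times$, and let $N_0\in\xi$. Let $\bar y$ be the geometric mean of $y_1^{N_0},\dots,y_n^{N_0}$. We claim that on all of $\mathbb H^n$

$$\sum_{N\in\xi}f(y^N)\le C\bar y.\tag{6}$$

Put $v^N=(\log(y_j^N/\bar y))_j$. By Lemma 9 its coordinate sum is bounded. So $f(y^N)\le C\bar y\exp(-|v^N|_\infty/n)$. If $v^N$ and $v^{N'}$ lie in the same unit cube, then $N'=\lambda N$ with $\|\lambda\|\le3$. So $\lambda\operatorname{tr}Nb$ is an integer of $E$ of size at most $3C_2$. Thus each unit cube contains $v^N$ for at most $C$ elements $N$. Summing over the cubes gives (6).

Put $\tau_\xi=\min_i\sup_{N\in\xi}h_i^N$. By Lemma 9 the sets $\{\tau_\xi>1\}$ are pairwise disjoint. Consider an $N$-balanced point with $N\in\xi$. There $\tau_\xi>3$, and (6) with $N_0=N$ shows that the sum in (6) is smaller than $C_4\tau_\xi$ for a suitable $C_4$. On $\{\tau_\xi>1\}$ define

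$$\Psi=\min\Big(\sum_{N\in\xi}f(y^N),\ C_4\tau_\xi\Big).$$

This is a positive concave function on $\mathbb R^n_{>0}$, evaluated at the harmonic functions $y_j^{N_0}$. Hence $\Psi$ is superharmonic. Each summand is superharmonic too, so $-\Delta\Psi\ge P\mu$. A positive concave function on $\mathbb R_{>0}^n$ is increasing in each variable, and it grows by a factor at most $\lambda$ under scaling by $\lambda\ge1$. Therefore $|\nabla\Psi|\le\Psi$.

The functions $\tau=\sup_\xi\tau_\xi$ and $\Psi$ descend to $S$ and to $\{\tau>1\}\subset S$, respectively. Put $\chi=\min(1,\max(0,\tau-2))$. For $Z>0$, the function $\min(\Psi,Z)$ is superharmonic with bounded gradient. Integrate its Laplacian against $\chi\chi_\nu$, with $\chi_\nu$ as in (F1), and let $\nu\to\infty$. This gives

$$\int_{\{\Psi<Z\}}P\le\int_S|\nabla\chi||\nabla\Psi|\le9C_4\,\mu(S).$$

Now let $Z\to\infty$. ∎

*Proof of Proposition 7.* Let $L$ be large. No constant $C$ below depends on $L$. Choose a smooth function $\kappa$ with $\kappa=0$ on $(-\infty,L]$, $\kappa'=1$ on $[2L,\infty)$ and $0\le\kappa''\le2/L$. Put $\psi=\kappa(\log h)$. Then

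$$\Delta\psi=\kappa''|\nabla\log h|^2+\kappa'\Delta\log h.$$

The first term lies in $[0,2/L]$ and the second in $[-1,0]$. By (F1) their sum has integral zero. So

$$\int_S|\Delta\psi|\le4\mu(S)/L.\tag{7}$$

Let $\theta\le0$ be the function with $\theta'=1-\kappa'$ which vanishes on $[2L,\infty)$. Put

$$U_Q=u_Qe^{2\psi},\qquad\Phi=\sum_{Q\in\mathcal Q}\theta(\log U_Q).$$

As $\psi\ge\log h-2L$, the summand of $Q$ is supported in $\{u_Qh^2\le e^{6L}\}$. Take $M$ so large that Lemma 10 applies with $Y=e^{6L}$. Then the supports are disjoint and locally finite, and $\Phi$ descends to $S$.

If $Q$ is constructed at a point $x$ above $X'$, then $u_Q(x)\le C$. Also $h(x)\le C$, since $\Lambda$ has a bounded basis there. So $\theta'(\log U_Q(x))=1$ for large $L$. Let $\Omega_Q=\{e^L\le U_Q\le e^{2L}\}$. The chain rule and (4) give

$$\Delta\Phi\ge w_{\min}1_{X'}-2|\Delta\psi|-\frac2L\sum_Q1_{\Omega_Q}|\nabla\log U_Q|^2.\tag{8}$$

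We claim that, for a suitable choice of $C_3$,

$$|\nabla\log U_Q|^2\le C(1+P)\quad\text{on }\Omega_Q.\tag{9}$$

Since $|\nabla\psi|\le1$, it suffices to bound $|\nabla\log u_Q|^2$. Where $u_Q\ge1$ we use (4).

Consider a point of $\Omega_Q$ with $u_Q<1$. There $\psi>0$, so $h>e^L$ and $\psi\le\log h-L$. Hence $u_Qh^2\ge e^{3L}$. By (5), for large $L$ there is an $N\in\mathcal N\cap Q$ with $h/C\le y_j^N\le Ch$ for all $j$. So the point is $N$-balanced, with $C_3$ independent of $L$.

As $u_Q<1$, all $e_{jl}$ have determinant $1$. We may thus choose coordinates in the factors with $e_{jl}=1$ and $1+N_j=T(\pm1)$. Then $y_j:=y_j^N=\operatorname{Im}z_j$ and $u_{jl}=|z_j-z_l|^2/(y_jy_l)$. Since $z_j-z_l$ is holomorphic, its derivative has norm $|\nabla(y_j-y_l)|$. By the Cauchy–Schwarz inequality,

$$|\nabla\log u_Q|^2\le8+8\sum_{j\sim l,\ j<l}\frac{|\nabla(y_j-y_l)|^2}{y_jy_lu_Q}.$$

Each denominator is at least $(y_j-y_l)^2$. It is also at least $u_Qh^2/C\ge1$. This proves (9).

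Apply (F2) to (8), and use Lemma 8, (7), (9) and Lemma 11. We get

$$\mu(S)/C\le\int_{X'}w_{\min}\le C\mu(S)/L.$$

This is false for large $L$. So (H) fails for the corresponding $M$. ∎

We can now verify both conditions of the criterion.

*Proof of Theorem 2.* We apply Theorem 1 to $\Gamma$ and $\mathcal O=D\cap\operatorname{End}(V)$. Here "bounded" means bounded in terms of $g$ and $d$.

For A), apply Proposition 6 to the subvariety of $A$ belonging to $E_i$. Let $a_i,b_i$ be the $q$-th powers of the monodromies of the two loops. They lie in the projection of $\Gamma$ to $D_i$. The three traces are bounded by the Schwarz lemma, and the commutator condition follows from (1).

For B), let $R$ be the ring generated by the traces of $\Gamma^{(2)}$. Start with $k=\mathbb Q$. Suppose that we have a proper subfield $k\subset E$ of bounded discriminant, and that $cO_k\subset R$ for a bounded $c\ge1$. Then $cR_k\subset R$. So Proposition 7 gives a bounded element $x\in R\setminus k$. The algebra $k[x]$ belongs to a finite list, and $R$ contains a bounded multiple of its maximal order. We repeat this with $k[x]$ in place of $k$. After at most $n$ steps we reach either $E$ or an algebra which is not a field.

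If $E$ is a field, it follows that $R$ is an order of bounded discriminant. If $E$ is a product of two fields, it follows that $R$ contains bounded non-zero multiples of both primitive idempotents. In general we apply these two cases to the subvarieties belonging to $E_i$ and to $E_i\times E_l$. For each $l\ne i$ we obtain an element of $R$ whose $i$-th component is a bounded positive integer and whose $l$-th component is zero. Their product over $l$ is a bounded multiple of the $i$-th idempotent $\varepsilon_i$. Since each projection of $R$ has bounded discriminant, B) follows.

i) By Lemma 1, $D$ is the centraliser of $\operatorname{End}(A)$ in $\operatorname{End}(V_{\mathbb Q})$. The adjoint involution of a polarisation sends $\gamma\in\Gamma$ to $\gamma^{-1}$, so it is the canonical involution of $D$. Thus $G(A)=\widehat{\mathcal O}^1$. As $\mathcal O$ is saturated in $\operatorname{End}(V)$, the elements acting trivially on $A[m]$ are those congruent to $1$ modulo $m$. Now apply Theorem 1.

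ii) By Theorem 1 only finitely many orders $\mathcal O$ occur. By the Jordan–Zassenhaus theorem each has finitely many lattices of rank at most $2g$, up to isomorphism. Finally $\operatorname{End}(A_{\bar K})=\operatorname{End}_{\mathcal O}(V)$.

iii) Apply the above to $A\times A'$, with lattice $V\oplus V'$. By (3) there is a bounded $c\geq1$ with $c\varepsilon_i\in\mathbb Z[\Gamma]$ for all $i$. This element has trace $c\dim\varepsilon_iV_{\mathbb Q}$ on $V$ and trace $c\dim\varepsilon_iV'_{\mathbb Q}$ on $V'$. If $A[N]\cong A'[N]$, the two traces are congruent modulo $N$. For $N>2gc$ they are therefore equal. As each $D_i$ is simple, $V_{\mathbb Q}$ and $V'_{\mathbb Q}$ are isomorphic $\Gamma$-modules. By Lemma 1 a multiple of the isomorphism is induced by an isogeny. It remains to replace $m$ by a multiple which exceeds $2gc$. ∎

We close with the resulting statement on curves in Hilbert modular varieties.

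**Corollary 12.** *Fix $n$ and $d$. Consider pairs $(F,\Gamma_0)$, where $F$ is a totally real field of degree $n$ and $\Gamma_0\subset\mathrm{SL}_2(O_F)$ is a congruence subgroup. For all but finitely many pairs, every irreducible curve of gonality at most $d$ in $\Gamma_0\backslash\mathbb H^n$ parametrises abelian varieties whose endomorphism algebra is larger than $F$. For $n=2$, every such curve is thus a Hirzebruch–Zagier curve.*

*Proof.* A cover of bounded degree of the normalised curve lifts to level $3$. It carries a non-isotrivial family $A$ with an action of $O_F$ and with monodromy in $\Gamma_0$. Suppose that $\operatorname{End}(A_{\bar K})\otimes\mathbb Q=F$. Then $A$ is geometrically simple, and Theorem 2 applies. Part ii) leaves finitely many $F$. Part i) shows that $\Gamma_0$ contains the principal congruence subgroup of a fixed level. For $n=2$, the curves along which there are additional endomorphisms are the Hirzebruch–Zagier curves (cf. [vdG, Ch. IX]). ∎
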